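\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=3.2cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\define}[1]{\textbf{#1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\SL}{SL}

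\title{Amplitudes and the Atiyah conjecture\\ for groups acting on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The strong Atiyah conjecture predicts that the kernel of a matrix over a group ring has rational von Neumann dimension, with a denominator determined by the finite subgroups.
We prove that the conjecture passes from the vertex stabilizers to any group of bounded torsion acting without inversions on a locally finite tree.
It therefore holds over $\C$ for all cocompact lattices in products of automorphism groups of locally finite trees, including the finitely presented simple groups of Burger and Mozes.
We also prove it for graphs of virtually compact special hyperbolic groups with quasiconvex edge groups and bounded torsion, and so for all graphs of finitely generated free groups.
The proofs treat von Neumann dimension as an additive amplitude. We replace each Hilbert module, functorially, by a one-parameter persistence module of algebraically defined submodules whose Hilbert function integrates to the original dimension.
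\end{abstract}

\section{Introduction}

The $L^2$-Betti numbers of a finite complex are von Neumann dimensions of kernels of matrices over a group ring, so a priori they are arbitrary non-negative real numbers.
Atiyah asked whether they are rational \cite{Ati76}.
In general they are not \cite{Aus13}, but the constructions in \cite{GLSZ00,Aus13} rely on finite subgroups of unbounded order.
Say that a group $G$ has \emph{bounded torsion} if the least common multiple $\lcm(G)$ of the orders of its finite subgroups is finite.
The \emph{strong Atiyah conjecture} over a field $K\subseteq\C$ asserts that, for such a group, the kernel on $\ell^2(G)^n$ of every matrix over $KG$ has dimension in $\frac1{\lcm(G)}\Z$.
For torsion-free groups and $K=\C$, this says that the division closure of $\C G$ in the algebra of affiliated operators is a skew field; see \cite{Lin93} and \cite[Ch.~10]{Luc02}.

Linnell proved the conjecture for a class containing the free groups and closed under elementary amenable extensions, assuming bounded torsion \cite{Lin93}.
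It was later established for suitable congruence subgroups \cite{FL06}, right-angled Artin and Coxeter groups \cite{LOS12}, virtually compact special groups \cite{Sch14}, locally indicable groups \cite{JL20}, and three-manifold groups \cite{KL24}.
For sofic groups, the conjecture over $\overline\Q$ implies the conjecture over $\C$ \cite{Jai19}.
These arguments depend on a supply of proper quotients, either finite or amenable.

It is natural to ask whether the conjecture also passes to amalgamated products and HNN extensions, that is, to groups acting on trees.
The closest result we know is due to S\'anchez-Peralta, who proved this when the edge groups are finite \cite{San24}.
For infinite edge groups, Fisher and S\'anchez-Peralta embed many of the resulting group algebras in abstract division rings \cite{FSP23}, but such an embedding does not compute von Neumann dimensions.
The lattices of Burger and Mozes \cite{BM00} show the difficulty.
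Each is an amalgam of two finitely generated free groups over a subgroup of finite index in both, and yet it is simple.
To the best of our knowledge, the conjecture was open for these groups, and was not known for any infinite finitely presented simple group.

Our approach has a parallel in persistence theory.
Giunti, Nolan, Otter and Waas \cite{GNOW} study \emph{amplitudes}, which are measures of size on abelian categories, and show that the additive amplitudes on suitably encoded persistence modules are exactly the integrals of Hilbert functions.
Our construction resembles this description, read in the opposite direction.
Von Neumann dimension is an additive amplitude with arbitrary real values, and we construct persistence modules that express it as the integral of a Hilbert function with discrete values.
Since the construction is functorial, it can be applied at all vertices and edges of a tree at once.
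No theorem of \cite{GNOW} is needed in the proofs.

In Section~\ref{S:hilbert} we introduce algebraic submodules of Hilbert modules.
In Section~\ref{S:persistence} we attach to an arbitrary submodule $E$ an increasing family $(E_s)_{0\le s<1}$ of algebraic ones, with
\[
\dim E=\int_0^1\dim E_s\,ds .
\]
This is a Harder--Narasimhan filtration \cite{HN75}, modelled on the filtration by rational subspaces that Faltings and W\"ustholz attach to a non-rational flag \cite{FW94}.
It can also be viewed as an analogue of threshold rounding in submodular optimization \cite{Lov83}.
We call a subgroup \emph{admissible} if induction from it commutes with this filtration, and we prove that subgroups of finite index are admissible.

In Section~\ref{S:trees} we express the dimension of a kernel as the Euler characteristic of a coefficient system on the tree.
This step is related to Linnell's argument for free groups, to Friedman's maximum excess of a sheaf on a graph \cite{Fri15}, and to results on atoms in free probability \cite{BBL21,MSY23}.
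For infinite edge groups it does not give integrality, because the spaces in the coefficient system are defined analytically.
The filtration removes this obstacle, and in Section~\ref{S:integrality} we prove that the conjecture passes to every graph of groups of bounded torsion with admissible edge groups (Theorem~\ref{T:main}).
This settles the case of locally finite trees (Corollary~\ref{C:locfin}).

Finally, in Section~\ref{S:applications} we deduce the conjecture over $\C$ for lattices in products of trees (Corollary~\ref{C:lattices}), for $\SL_2(\Q)$, and for graphs of virtually compact special hyperbolic groups with quasiconvex edge groups (Theorem~\ref{T:special}).
We do not settle the inheritance problem for arbitrary edge groups; see Remark~\ref{R:open}.

\section{Amplitudes on Hilbert modules}\label{S:hilbert}

We first recall the measure of size that we work with. We then single out the submodules that can be described by finitely many equations over the group ring.

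\begin{notation}
We fix a subfield $K\subseteq\C$. All groups are discrete.
A \define{free set} over $G$ is a free left $G$-set $\Omega$ with finitely many orbits, possibly empty.
We regard $\Omega$ as an orthonormal basis of $\ell^2(\Omega)$.
A \define{submodule} of $\ell^2(\Omega)$ is a closed $G$-invariant subspace.
\end{notation}

\subsection{Von Neumann dimension}

\begin{definition}
The \define{dimension} of a submodule $E\subseteq\ell^2(\Omega)$ is
\[
\dim_GE\coloneqq\sum_\omega\langle P_E\,\omega,\omega\rangle ,
\]
where $P_E$ is the orthogonal projection onto $E$ and $\omega$ runs over orbit representatives.
We omit the subscript when the group is clear.
\end{definition}

In the language of \cite{GNOW}, dimension is a strict additive amplitude on the finitely generated projective modules over the algebra of affiliated operators.
We only need the Hilbert space form of this statement \cite[Thm.~1.12]{Luc02}: the zero submodule is the only one of dimension $0$, and every bounded equivariant map $f$ defined on $E$ satisfies
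\begin{equation}\label{E:additive}
\dim E=\dim\ker f+\dim\overline{f(E)} .
\end{equation}
In particular, dimension is monotone, and nested submodules of equal dimension coincide.

Let $f\colon\ell^2(\Omega)\to\ell^2(\Omega')$ be bounded and equivariant, and let $F\subseteq\ell^2(\Omega)$ and $F'\subseteq\ell^2(\Omega')$ be submodules.
Applying \eqref{E:additive} to the map $(x,x')\mapsto fx-x'$ on $F\oplus F'$ gives
\begin{equation}\label{E:modular}
\dim\bigl(F\cap f^{-1}F'\bigr)+\dim\overline{fF+F'}=\dim F+\dim F' .
\end{equation}

If $H\le G$ and $\Xi$ is a free set over $H$, then $G\times_H\Xi$ is a free set over $G$, and every free set over $G$ has this form.
We have $\ell^2(G\times_H\Xi)=\bigoplus_{gH}g\,\ell^2(\Xi)$, where infinite sums are Hilbert sums.
For a submodule $E\subseteq\ell^2(\Xi)$ put
\[
\Ind E=\Ind_H^GE\coloneqq\bigoplus_{gH}gE .
\]
Equivariant operators are induced in the same way.
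Induction preserves dimension and commutes with intersections, preimages and closures of images.
If $[G:H]<\infty$, then a free set over $G$ is also a free set over $H$. The resulting restriction satisfies $\dim_H\Res E=[G:H]\dim_GE$.

\subsection{Algebraic submodules}

\begin{definition}
An operator $\ell^2(\Omega)\to\ell^2(\Omega')$ is \define{finitary} if it is the bounded extension of a $KG$-linear map $K[\Omega]\to K[\Omega']$.
A positive integer $d$ is a \define{denominator} of $G$ if the kernel of every finitary operator has dimension in $\frac1d\Z$.
\end{definition}

Once orbit representatives are chosen, finitary operators are the same as matrices over $KG$.
Thus $G$ satisfies the strong Atiyah conjecture over $K$ exactly when $\lcm(G)$ is a denominator of $G$.
Multiples of denominators are denominators, and the order of a finite group is a denominator of it.
Since induction preserves dimension, denominators pass to subgroups and to directed unions.

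\begin{definition}
A submodule of $\ell^2(\Omega)$ is \define{algebraic} if it has the form $\overline{B(\ker A)}$ for finitary operators $A$ and $B$ with a common domain.
\end{definition}

Both $0$ and $\ell^2(\Omega)$ are algebraic.
Induction, and restriction to subgroups of finite index, preserve algebraic submodules.

\begin{lemma}\label{L:algebraic}
Let $F\subseteq\ell^2(\Omega)$ and $F'\subseteq\ell^2(\Omega')$ be algebraic, and let $f\colon\ell^2(\Omega)\to\ell^2(\Omega')$ be finitary.
\begin{enumerate}
\item If $d$ is a denominator of $G$, then $\dim F\in\frac1d\Z$.
\item The submodules $F^-=F\cap f^{-1}F'$ and $F^+=\overline{fF+F'}$ are algebraic.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $F=\overline{B(\ker A)}$ and $F'=\overline{B'(\ker A')}$.
By \eqref{E:additive},
\begin{equation}\label{E:dimalg}
\dim F=\dim\ker A-\dim(\ker A\cap\ker B).
\end{equation}
Both terms on the right are dimensions of kernels of finitary operators, which proves 1.

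Consider the map $(x,x')\mapsto fBx-B'x'$ on $\ker A\oplus\ker A'$.
The closure of its image is $F^+$, so $F^+$ is algebraic.
Its kernel $P$ is the kernel of a finitary operator, and
\[
\dim P=\dim\ker A+\dim\ker A'-\dim F^+ .
\]
The map $b\colon P\to F^-$ given by $b(x,x')=Bx$ has kernel $(\ker A\cap\ker B)\oplus(\ker A'\cap\ker B')$.
By \eqref{E:additive}, \eqref{E:dimalg} and \eqref{E:modular},
\[
\dim\overline{b(P)}=\dim F+\dim F'-\dim F^+=\dim F^- .
\]
Hence $F^-=\overline{b(P)}$ is algebraic.
\end{proof}

\section{Persistence modules of algebraic submodules}\label{S:persistence}

In this section we write the dimension of an arbitrary submodule as the integral of a Hilbert function.
Throughout the section, $G$ is a group that has a denominator.

\subsection{The algebraic filtration}

\begin{definition}
Let $E\subseteq\ell^2(\Omega)$ be a submodule and $s\in[0,1]$.
For an algebraic submodule $F\subseteq\ell^2(\Omega)$ set
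\[
\theta^E_s(F)\coloneqq\dim(F\cap E)-(1-s)\dim F,
\qquad\text{and put}\qquad
h_E(s)\coloneqq\sup_F\theta^E_s(F).
\]
\end{definition}

Note that $h_E(0)=0$ and $h_E(1)=\dim E$.

\begin{lemma}\label{L:exchange}
Let $f,F,F',F^\pm$ be as in Lemma~\ref{L:algebraic}, and let $E\subseteq\ell^2(\Omega)$ and $E'\subseteq\ell^2(\Omega')$ be submodules with $fE\subseteq E'$.
Then, for $s\le s'$,
\[
\theta^E_s(F^-)+\theta^{E'}_{s'}(F^+)\ \ge\ \theta^E_s(F)+\theta^{E'}_{s'}(F').
\]
\end{lemma}

\begin{proof}
We have $(F\cap E)\cap f^{-1}(F'\cap E')=F^-\cap E$ and $f(F\cap E)+(F'\cap E')\subseteq F^+\cap E'$.
So \eqref{E:modular}, applied to $F\cap E$ and $F'\cap E'$, gives
\[
\dim(F^-\cap E)+\dim(F^+\cap E')\ge\dim(F\cap E)+\dim(F'\cap E').
\]
Subtracting $1-s$ times \eqref{E:modular} proves the claim for $s'=s$.
The general case follows by adding the inequality $(s'-s)\dim F^+\ge(s'-s)\dim F'$.
\end{proof}

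\begin{proposition}\label{P:filtration}
For each submodule $E\subseteq\ell^2(\Omega)$ and each $s\in[0,1)$, the function $\theta^E_s$ attains its supremum, and there is a largest maximizer $E_s$. Moreover:
\begin{enumerate}
\item If $f$ is finitary, $fE\subseteq E'$ and $s\le s'<1$, then $fE_s\subseteq E'_{s'}$.
\item The function $h_E$ is piecewise linear, with right derivative $\dim E_s$ at $s$. In particular,
\[
h_E(s)=\int_0^s\dim E_u\,du
\qquad\text{and}\qquad
\dim E=\int_0^1\dim E_u\,du .
\]
\item If $E$ is algebraic, then $E_s=E$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{L:algebraic}, the algebraic submodules of $\ell^2(\Omega)$ have only finitely many dimensions $r$.
Let $a_r$ be the supremum of $\dim(F\cap E)$ over those of dimension $r$. Then
\begin{equation}\label{E:max}
h_E(s)=\max_r\bigl(a_r-(1-s)r\bigr).
\end{equation}
Fix $s$, and write $h=h_E(s)$ and $\theta=\theta^E_s$.
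Let $r$ be the largest index attaining the maximum in \eqref{E:max}.
Choose $\eta>0$ such that $\theta(F)\le h-2\eta$ whenever $\dim F>r$.

There is an algebraic $F$ with $\dim F=r$ and $\theta(F)>h-\eta$.
If $F'$ is another, then Lemma~\ref{L:exchange} for the identity map gives $\theta(\overline{F+F'})>h-2\eta$.
Thus $\dim\overline{F+F'}\le r$, which forces $F=F'$.
Call this unique submodule $E_s$.
The supremum of $\theta$ in dimension $r$ is $h$, so $\theta(E_s)=h$.
If $F$ is any maximizer, then so is $\overline{F+E_s}$, by Lemma~\ref{L:exchange}.
Its dimension is therefore at most $r$, and $F\subseteq E_s$.

For 1, apply Lemma~\ref{L:exchange} to $F=E_s$ and $F'=E'_{s'}$.
As $\theta^E_s(F^-)\le\theta^E_s(F)$, the submodule $F^+$ maximizes $\theta^{E'}_{s'}$. Hence $fE_s\subseteq F^+\subseteq E'_{s'}$.

For 2, the right derivative of \eqref{E:max} is the largest slope $r$ attaining the maximum, and this is $\dim E_s$.

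For 3, note that
\[
\theta^E_s(F)=s\dim(F\cap E)-(1-s)\bigl(\dim F-\dim(F\cap E)\bigr)\le s\dim E .
\]
Equality holds for $F=E$, and it implies $F\subseteq E$.
\end{proof}

\begin{definition}
We call $(E_s)_{0\le s<1}$ the \define{algebraic filtration} of $E$.
\end{definition}

By part 1, this is a persistence module over $[0,1)$ that depends functorially on $E$.
Its Hilbert function $s\mapsto\dim E_s$ is a step function with values in $\frac1d\Z$, for any denominator $d$ of $G$.
The construction involves no choices, so it commutes with isomorphisms of pairs $(G,\Omega)$.

\begin{example}
Let $G=\Omega=\Z$, and identify $\ell^2(\Z)$ with the square-integrable functions on the circle.
The only algebraic submodules are $0$ and $\ell^2(\Z)$.
If $E$ consists of the functions supported on an arc of normalized length $a$, then $E_s=0$ for $s<1-a$ and $E_s=\ell^2(\Z)$ for $s\ge1-a$.
Thus $E$ is replaced by a single bar of length $a=\dim E$.
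\end{example}

\subsection{Admissible subgroups}

We next study how the algebraic filtration behaves under change of group.

\begin{lemma}\label{L:restriction}
If $H\le G$ has finite index, then $(\Res E)_s=\Res(E_s)$ for every submodule $E\subseteq\ell^2(\Omega)$ over $G$ and every $s\in[0,1)$.
\end{lemma}

\begin{proof}
Suppose first that $H$ is normal, and put $F=(\Res E)_s$.
Each $g\in G$ defines an automorphism of the pair $(H,\Omega)$ that preserves $E$. Hence $F$ is $G$-invariant.
The map $\ell^2(G\times_H\Omega)\to\ell^2(\Omega)$ given by $[g,\omega]\mapsto g\omega$ is finitary over $G$, and it sends $\Ind F$ onto $F$.
So $F$ is algebraic over $G$.
Every algebraic submodule over $G$ is algebraic over $H$, and on such submodules $\theta_s^{\Res E}=[G:H]\,\theta^E_s$.
Therefore $F$ is also the largest maximizer of $\theta^E_s$.

In general, apply the normal case to the normal core of $H$ in $G$, viewed first as a subgroup of $G$ and then as a subgroup of $H$.
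\end{proof}

\begin{lemma}\label{L:equivalent}
Let $H\le G$, and let $E$ be a submodule over $H$. Then $h_E\le h_{\Ind E}$, and the following are equivalent:
\begin{enumerate}
\item $(\Ind E)_s=\Ind(E_s)$ for all $s\in[0,1)$;
\item $(\Ind E)_s\subseteq\Ind(E_s)$ for all $s\in[0,1)$;
\item $h_{\Ind E}=h_E$.
\end{enumerate}
\end{lemma}

\begin{proof}
For algebraic $F$, the submodule $\Ind F$ is algebraic and $\theta_s^{\Ind E}(\Ind F)=\theta^E_s(F)$. This gives $h_E\le h_{\Ind E}$.
Clearly 1 implies 2, and 2 implies 3 by the integral formula for $h$.
If 3 holds, then $\Ind(E_s)$ maximizes $\theta_s^{\Ind E}$, so it is contained in $(\Ind E)_s$.
The dimensions of these two submodules are right derivatives of the same function, so the submodules are equal.
\end{proof}

\begin{definition}
A subgroup $H$ is \define{admissible} in $G$ if the conditions of Lemma~\ref{L:equivalent} hold for every free set $\Xi$ over $H$ and every submodule $E\subseteq\ell^2(\Xi)$.
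\end{definition}

Conjugates of admissible subgroups are admissible.

\begin{proposition}\label{P:admissible}
Let $H\le L\le G$.
\begin{enumerate}
\item If $[G:H]<\infty$, then $H$ is admissible in $G$.
\item If $K=\C$ and $H$ is finite, then $H$ is admissible in $G$.
\item If $H$ is admissible in $L$ and $L$ is admissible in $G$, then $H$ is admissible in $G$.
\item If $H$ is admissible in $G$, then $H$ is admissible in $L$.
\item If $H$ is admissible in $G$ and $[L:H]<\infty$, then $L$ is admissible in $G$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. The projection $\ell^2(G\times_H\Xi)\to\ell^2(\Xi)$ onto the summand of the trivial coset is finitary over $H$, and it maps $\Ind E$ into $E$.
By Lemma~\ref{L:restriction} and functoriality, it maps $(\Ind E)_s$ into $E_s$.
Since $(\Ind E)_s$ is $G$-invariant, its projection to each summand $g\,\ell^2(\Xi)$ lies in $gE_s$.
Thus $(\Ind E)_s\subseteq\Ind(E_s)$.

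2. Here $P_E$ is finitary, so $E$ and $\Ind E$ are algebraic. Apply part 3 of Proposition~\ref{P:filtration}.

3 and 4 follow from the inequalities $h_E\le h_{\Ind_H^LE}\le h_{\Ind_H^GE}$.

5. Let $E\subseteq\ell^2(\Xi)$ be a submodule over $L$.
Define a finitary operator $u\colon\ell^2(\Xi)\to\ell^2(L\times_H\Xi)$ by $u(\omega)=\sum_{lH}[l,l^{-1}\omega]$.
Every submodule $D\subseteq\ell^2(\Xi)$ over $L$ satisfies $u^{-1}(\Ind_H^L\Res D)=D$.
Hence $U=\Ind_L^Gu$ satisfies
\[
U^{-1}(\Ind_H^G\Res D)=\Ind_L^GD .
\]
Take $D=E$. By functoriality, $U$ maps $(\Ind_L^GE)_s$ into $(\Ind_H^G\Res E)_s$.
By admissibility of $H$ and Lemma~\ref{L:restriction}, the latter equals $\Ind_H^G\Res(E_s)$.
Taking $D=E_s$ now gives $(\Ind_L^GE)_s\subseteq\Ind_L^G(E_s)$.
\end{proof}

\section{Amplitudes of coefficient systems on trees}\label{S:trees}

In this section $G$ is an arbitrary group acting without inversions on a tree $T$, which need not be locally finite.
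We fix an invariant orientation, and write $\eps^-$ and $\eps^+$ for the endpoints of an edge $\eps$.
A \define{cell} is a vertex or an edge, and $G_x$ is the stabilizer of a cell $x$.

\begin{definition}
A \define{tree decomposition} of a free set $\Omega$ assigns to each $\omega\in\Omega$ a non-empty finite subtree $Y_\omega\subseteq T$, with $Y_{g\omega}=gY_\omega$.
For a cell $x$ we put $\Omega_x\coloneqq\{\omega\mid x\text{ is a cell of }Y_\omega\}$.
\end{definition}

The pairs $(\omega,x)$ with $\omega\in\Omega_x$ form a free set over $G$.
It is the disjoint union of the sets $G\times_{G_x}\Omega_x$, where $x$ runs over representatives of the orbits of cells.
Hence each $\Omega_x$ is a free set over $G_x$, and $\Omega_x$ is empty outside finitely many orbits of cells.
If $v$ is an endpoint of $\eps$, then $\Omega_\eps\subseteq\Omega_v$.

\begin{definition}
A \define{coefficient system} $W$ consists of closed subspaces $W_x\subseteq\ell^2(\Omega_x)$ such that $gW_x=W_{gx}$, and $W_v|_{\Omega_\eps}\subseteq W_\eps$ whenever $v$ is an endpoint of $\eps$.
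Its \define{module of sections} and its \define{Euler characteristic} are
\begin{align*}
\Sec(W)&\coloneqq\{\xi\in\ell^2(\Omega)\mid \xi|_{\Omega_v}\in W_v\text{ for every vertex }v\},\\
\chi(W)&\coloneqq\sum_v\dim_{G_v}W_v-\sum_\eps\dim_{G_\eps}W_\eps ,
\end{align*}
where the sums run over representatives of the orbits of vertices and of edges.
\end{definition}

\begin{example}
A submodule $V\subseteq\ell^2(\Omega)$ \define{generates} the coefficient system $V_\bullet$ with $V_x=\overline{V|_{\Omega_x}}$.
We always have $V\subseteq\Sec(V_\bullet)$.
\end{example}

\begin{proposition}\label{P:euler}
Every coefficient system satisfies $\chi(W)\le\dim_G\Sec(W)$.
Equality holds if $W$ is generated by a submodule of $\ell^2(\Omega)$.
\end{proposition}

\begin{proof}
Let $C^0=\bigoplus_vW_v$ and $C^1=\bigoplus_\eps W_\eps$, with sums over all vertices and all edges.
These are finite sums of induced submodules, and $\dim_GC^0-\dim_GC^1=\chi(W)$.
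Define
\[
\delta\colon C^0\to C^1,\qquad(\delta\eta)_\eps=\eta_{\eps^+}|_{\Omega_\eps}-\eta_{\eps^-}|_{\Omega_\eps}.
\]
This map is equivariant. It is bounded because the subtrees $Y_\omega$ have bounded size.
Each $Y_\omega$ is non-empty and connected, so $\xi\mapsto(\xi|_{\Omega_v})_v$ is a bounded equivariant bijection from $\Sec(W)$ onto $\ker\delta$.
By \eqref{E:additive},
\[
\dim\Sec(W)=\chi(W)+\dim C^1-\dim\overline{\delta C^0}\ \ge\ \chi(W).
\]

Now let $W=V_\bullet$. We must show that $\delta$ has dense image.
Let $\zeta\in C^1$ be orthogonal to the image.
Fix $\xi\in V$, and put
\[
c(\eps)=\langle\xi|_{\Omega_\eps},\zeta_\eps\rangle .
\]
The sum $\sum_\eps\|\xi|_{\Omega_\eps}\|^2$ is finite, again because the $Y_\omega$ have bounded size.
By the Cauchy--Schwarz inequality, $\sum_\eps|c(\eps)|<\infty$.

For a vertex $v$, let $\eta\in C^0$ be equal to $\xi|_{\Omega_v}$ at $v$ and zero elsewhere.
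The equation $\langle\delta\eta,\zeta\rangle=0$ reads
\[
\sum_{\eps^+=v}c(\eps)-\sum_{\eps^-=v}c(\eps)=0 .
\]
Fix an edge $\eps_0$, and sum these equations over the vertices of the component of $T\setminus\eps_0$ that contains $\eps_0^+$.
The sum converges absolutely, and every edge inside that component cancels.
As $T$ is a tree, what remains is $c(\eps_0)=0$.

This holds for all $\xi\in V$, so $\zeta_{\eps_0}$ is orthogonal to $V_{\eps_0}$.
Since $\zeta_{\eps_0}\in V_{\eps_0}$, we conclude that $\zeta_{\eps_0}=0$. Hence $\zeta=0$.
\end{proof}

\section{Integrality of amplitudes}\label{S:integrality}

We now combine the last two sections.

\begin{theorem}\label{T:main}
Let $G$ act without inversions on a tree $T$. Suppose that:
\begin{enumerate}
\item $d$ is a denominator of every vertex stabilizer;
\item every edge stabilizer is admissible in the stabilizers of both endpoints of the edge.
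\end{enumerate}
Then $d$ is a denominator of $G$, and every vertex stabilizer is admissible in $G$.
\end{theorem}

\begin{remark}\label{R:open}
The second conclusion allows the theorem to be iterated, which we do in Section~\ref{SS:special}.
We do not know whether every subgroup of a group with a denominator is admissible.
A positive answer would show that the strong Atiyah conjecture passes to all graphs of groups of bounded torsion.
\end{remark}

Both conclusions follow from one statement, in which we assume the hypotheses of the theorem.

\begin{proposition}\label{P:rounding}
Let $H$ be the stabilizer of a vertex $v_0$, let $E\subseteq\ell^2(\Xi)$ be a submodule over $H$, and let $C\colon\ell^2(\Omega)\to\ell^2(G\times_H\Xi)$ be finitary over $G$.
Then there is a step function $c\colon[0,1)\to\frac1d\Z$ such that
\[
\int_0^1c(s)\,ds=\dim_GC^{-1}(\Ind E)
\qquad\text{and}\qquad
c(s)\le\dim_GC^{-1}\bigl(\Ind(E_s)\bigr)\ \text{ for all }s.
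\]
\end{proposition}

\begin{proof}
We first make the condition $C\xi\in\Ind E$ local.
For $v=gv_0$, put $\Xi_v=g\Xi\subseteq G\times_H\Xi$ and $E_v=gE$.
The sets $\Xi_v$ partition $G\times_H\Xi$.
For each orbit representative $\omega\in\Omega$, choose a non-empty finite subtree $Y_\omega$ that contains every $v\in Gv_0$ for which the support of $C\omega$ meets $\Xi_v$.
Extend this choice equivariantly to a tree decomposition of $\Omega$.
For $v\in Gv_0$ we then have
\[
(C\xi)|_{\Xi_v}=C_v(\xi|_{\Omega_v})\qquad\text{for all }\xi\in\ell^2(\Omega),
\]
where $C_v\colon\ell^2(\Omega_v)\to\ell^2(\Xi_v)$ is finitary over $G_v$.

Put $V=C^{-1}(\Ind E)$.
By continuity, $C_vV_v\subseteq E_v$ for all $v\in Gv_0$.
So every section of $V_\bullet$ lies in $V$, and $\Sec(V_\bullet)=V$.
By Proposition~\ref{P:euler},
\begin{equation}\label{E:exact}
\chi(V_\bullet)=\dim_GV .
\end{equation}

All cell stabilizers have denominator $d$.
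For $s\in[0,1)$ we may therefore define $W^s_x=(V_x)_s$, using the algebraic filtration over $G_x$.
We claim that $W^s$ is a coefficient system.
It is equivariant because the filtration involves no choices.
Let $v$ be an endpoint of $\eps$. Restriction to the edges in the $G_v$-orbit of $\eps$ defines an operator
\[
\rho\colon\ell^2(\Omega_v)\longrightarrow\bigoplus_{\eps'\in G_v\eps}\ell^2(\Omega_{\eps'})=\ell^2(G_v\times_{G_\eps}\Omega_\eps).
\]
It is finitary over $G_v$, since each $Y_\omega$ is finite, and it maps $V_v$ into $\Ind_{G_\eps}^{G_v}V_\eps$.
By functoriality and admissibility,
\[
\rho(W^s_v)\subseteq\bigl(\Ind_{G_\eps}^{G_v}V_\eps\bigr)_s=\Ind_{G_\eps}^{G_v}W^s_\eps .
\]
The component at $\eps$ gives $W^s_v|_{\Omega_\eps}\subseteq W^s_\eps$, which proves the claim.

Set $c(s)=\chi(W^s)$.
This is a finite signed sum of Hilbert functions of algebraic filtrations, so it is a step function with values in $\frac1d\Z$.
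Integrating term by term and using \eqref{E:exact}, we obtain $\int_0^1c(s)\,ds=\dim_GV$.

Finally, for $v=gv_0$, functoriality gives $C_vW^s_v\subseteq(E_v)_s=gE_s$.
Hence $\Sec(W^s)\subseteq C^{-1}(\Ind(E_s))$, and the bound on $c(s)$ follows from Proposition~\ref{P:euler}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Fix a vertex stabilizer $H$, and recall that every free set over $G$ is induced from $H$.
Let $C$ be a finitary operator over $G$, and apply Proposition~\ref{P:rounding} with $E=0$.
The function $c$ is bounded above by $\dim\ker C$, and its integral over $[0,1)$ equals $\dim\ker C$.
So $c(s)=\dim\ker C$ for some $s$, and $\dim\ker C\in\frac1d\Z$.
Thus $d$ is a denominator of $G$.

To see that $H$ is admissible, let $E\subseteq\ell^2(\Xi)$ be a submodule over $H$.
Let $F=\overline{B(\ker A)}$ be an algebraic submodule of $\ell^2(G\times_H\Xi)$, and write the target of $A$ as $\ell^2(G\times_H\Xi')$.
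Put $C=(A,B)$.
For every submodule $D\subseteq\ell^2(\Xi)$, two applications of \eqref{E:modular} give
\begin{align*}
\dim C^{-1}\bigl(\Ind(0\oplus D)\bigr)
&=\dim\ker A+\dim\Ind D-\dim\overline{F+\Ind D}\\
&=\dim\ker A-\dim F+\dim(F\cap\Ind D).
\end{align*}
Functoriality for the two coordinate projections of $\ell^2(\Xi')\oplus\ell^2(\Xi)$ shows that $(0\oplus E)_u\subseteq0\oplus E_u$.
Apply Proposition~\ref{P:rounding} to $C$ and $0\oplus E$, and cancel the constant $\dim\ker A-\dim F$.
For every $s\in[0,1]$ we get
\[
\dim(F\cap\Ind E)\le\int_0^1\dim\bigl(F\cap\Ind(E_u)\bigr)\,du
\le\int_0^s\dim E_u\,du+(1-s)\dim F .
\]
That is, $\theta_s^{\Ind E}(F)\le h_E(s)$.
Taking the supremum over $F$ gives $h_{\Ind E}\le h_E$, and Lemma~\ref{L:equivalent} completes the proof.
\end{proof}

\begin{corollary}\label{C:locfin}
Let $G$ act without inversions on a locally finite tree.
Every common denominator of the vertex stabilizers is a denominator of $G$.
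In particular, if $G$ has bounded torsion and all vertex stabilizers satisfy the strong Atiyah conjecture over $K$, then so does $G$.
\end{corollary}

\begin{proof}
Each edge stabilizer has finite index in the stabilizers of its endpoints, so it is admissible in them by Proposition~\ref{P:admissible}.
For the last assertion take $d=\lcm(G)$, which is a multiple of $\lcm(G_v)$ for every $v$.
\end{proof}

\begin{remark}
For $K=\C$, Proposition~\ref{P:admissible} also allows finite edge groups, alone or together with edge groups of finite index.
With finite edge groups only, this recovers the inheritance theorem of \cite{San24} over $\C$.
\end{remark}

\section{Applications to the Atiyah conjecture}\label{S:applications}

From now on $K=\C$. This is the strongest form of the conjecture, as it implies the conjecture over every subfield.

\subsection{Products of trees}

\begin{theorem}\label{T:products}
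Let $G$ act without inversions on each of the locally finite trees $T_1,\dots,T_k$.
If $d$ is a denominator of the stabilizer of every vertex of $T_1\times\dots\times T_k$, then $d$ is a denominator of $G$.
\end{theorem}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial.
The stabilizer of a vertex of $T_1$ satisfies the hypothesis for $T_2,\dots,T_k$, so it has denominator $d$.
Now apply Corollary~\ref{C:locfin} to $T_1$.
\end{proof}

\begin{corollary}\label{C:lattices}
Let $T_1,\dots,T_k$ be locally finite trees.
Every discrete subgroup of $\Aut(T_1)\times\dots\times\Aut(T_k)$ with bounded torsion satisfies the strong Atiyah conjecture over $\C$.
In particular, every cocompact lattice in this group does.
\end{corollary}

\begin{proof}
Subdivide the trees to remove inversions.
By discreteness, the stabilizers of the vertices of the product are finite.
Their orders divide $\lcm(G)$, so Theorem~\ref{T:products} applies with $d=\lcm(G)$.
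A cocompact lattice has bounded torsion: each finite subgroup fixes a vertex of the subdivided product, and the vertex stabilizers have bounded order.
\end{proof}

\begin{example}
Burger and Mozes construct cocompact lattices $G\le\Aut(T_1)\times\Aut(T_2)$ that are finitely presented, torsion-free and simple \cite{BM00}.
By Corollary~\ref{C:lattices}, the $L^2$-Betti numbers of every free cocompact $G$-CW complex are integers, and every non-zero element of $\C G$ acts injectively on $\ell^2(G)$.
The proof for these groups uses no previously known case of the conjecture.
\end{example}

\begin{example}
The group $\SL_2(\Q)$ satisfies the strong Atiyah conjecture over $\C$.
Its finite subgroups have orders $1,2,3,4$ and $6$, so we must show that $12$ is a denominator.
By passing to a directed union, it suffices to treat $\SL_2(\Z[1/n])$.
This group acts without inversions on the Bruhat--Tits tree of $\SL_2(\Q_p)$ for each prime $p\mid n$, and these trees are locally finite \cite{Ser80}.
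The vertex stabilizers in their product are commensurable with $\SL_2(\Z)$, hence finitely generated and virtually free.
Each such group is the fundamental group of a finite graph of finite groups \cite{KPS73}, so here it has denominator $12$ by Corollary~\ref{C:locfin}.
Theorem~\ref{T:products} finishes the argument.
\end{example}

\subsection{Graphs of special groups}\label{SS:special}

We end with a class of examples in which the edge groups may be infinite and of infinite index.
We refer to \cite{HW08} for cube complexes.

\begin{theorem}\label{T:special}
Let $G$ be the fundamental group of a graph of groups, and suppose that $G$ has bounded torsion.
Assume that every vertex group is hyperbolic and virtually compact special, and that every edge group is quasiconvex in the adjacent vertex groups.
Then $G$ satisfies the strong Atiyah conjecture over $\C$.
\end{theorem}

\begin{remark}
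We do not assume that $G$ is hyperbolic or residually finite, or that the edge groups are malnormal.
The theorem covers every graph of finitely generated free groups or closed hyperbolic surface groups with finitely generated edge groups.
\end{remark}

For a finite simplicial graph $\Gamma$, let $A_\Gamma$ be its right-angled Artin group and $S_\Gamma$ its Salvetti complex.
Call a subgroup of $A_\Gamma$ \define{convex} if it is conjugate to the image of $\pi_1Y$ under a local isometry $Y\to S_\Gamma$, where $Y$ is a compact connected non-positively curved cube complex.
Local isometries are injective on fundamental groups.
The first assertion of the next proposition is known \cite{LOS12,Jai19}; we obtain it in the course of the induction.

\begin{proposition}\label{P:raag}
The group $A_\Gamma$ has denominator $1$, and its convex subgroups are admissible.
\end{proposition}

\begin{proof}
We use induction on the number of vertices of $\Gamma$, the empty graph being trivial.
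For a vertex $a$, the group $A_\Gamma$ is an HNN extension of $A_{\Gamma-a}$ in which both associated subgroups equal the convex subgroup $A_{\lk(a)}$.
By the inductive hypothesis and Theorem~\ref{T:main}, $A_\Gamma$ has denominator $1$ and $A_{\Gamma-a}$ is admissible in it.
Parts 3 and 4 of Proposition~\ref{P:admissible} now give the following.
\begin{itemize}
\item[$(*)$] For every vertex $a$, each $A_\Gamma$-conjugate of a convex subgroup of $A_{\Gamma-a}$ is admissible in every subgroup of $A_\Gamma$ that contains it.
\end{itemize}

Let $Y\to S_\Gamma$ be a local isometry as above.
We use the canonical completion of Haglund and Wise \cite{HW08}, and recall its construction.
The edges of $Y$, which we call \emph{old}, are oriented and labelled by vertices of $\Gamma$.
The old $a$-edges divide the vertex set $Y^0$ into directed cycles and directed paths, where a path may be a single vertex.
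Close each path by one \emph{new} $a$-edge from its end to its beginning.
This defines a permutation $\sigma_a$ of $Y^0$.

Suppose that $a$ and $b$ are adjacent in $\Gamma$.
Since $Y\to S_\Gamma$ is a local isometry, each corner formed by an old $a$-edge and an old $b$-edge spans a square.
So if an old $b$-edge runs from $y$ to $y'$, then the old $b$-edges map the $a$-path or $a$-cycle through $y$ isomorphically onto the one through $y'$.
It follows that $\sigma_a$ is an automorphism of the directed graph of old $b$-edges.
In particular, $\sigma_a$ commutes with $\sigma_b$ and preserves the set of initial vertices of old $b$-edges.

The permutations $\sigma_a$ therefore define a finite connected cover $Z\to S_\Gamma$ that contains $Y$ and has the same vertices.
By the preceding paragraph, opposite edges of a square of $Z$ are both old or both new.
A cube of $Z$ whose edges are all old lies in $Y$, again because $Y\to S_\Gamma$ is a local isometry.

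Put $Z_0=Z$.
If $Z_j$ contains a new edge, labelled $a$ say, let $P$ be the hyperplane of $Z_j$ dual to it.
Form $Z_{j+1}$ by deleting the open cubes that meet $P$.
Only new edges are deleted, so $Z_{j+1}$ contains $Y$ and is connected.
Its vertex links are full subcomplexes of those of $Z_j$, so $Z_{j+1}\to S_\Gamma$ is a local isometry.
After finitely many steps we reach $Z_r=Y$.

The edges dual to $P$ have the same label and are coherently oriented, so $P$ is embedded and two-sided.
Thus $Z_j$ is obtained from $Z_{j+1}$ by attaching $P\times[0,1]$ along its two ends.
On each end, the induced map $P\to S_\Gamma$ is a local isometry with image in $S_{\lk(a)}\subseteq S_{\Gamma-a}$.
Hence $\pi_1Z_j$ is an HNN extension of $\pi_1Z_{j+1}$, and both associated subgroups are admissible in $\pi_1Z_{j+1}$ by $(*)$.
By Theorem~\ref{T:main}, $\pi_1Z_{j+1}$ is admissible in $\pi_1Z_j$.
Since $\pi_1Z$ has finite index in $A_\Gamma$, parts 1 and 3 of Proposition~\ref{P:admissible} show that $\pi_1Y$ is admissible in $A_\Gamma$.
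\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:special}]
We use three published results.
\begin{enumerate}
\item A compact special cube complex admits a local isometry to the Salvetti complex of a finite graph \cite{HW08}.
\item If a hyperbolic group acts properly and cocompactly on a CAT(0) cube complex, then each quasiconvex subgroup acts cocompactly on a non-empty convex subcomplex \cite{Hag08,SW15}.
\item Virtually compact special groups satisfy the strong Atiyah conjecture over $\C$ \cite{Sch14,Jai19}.
\end{enumerate}
Let $L$ be a vertex group and $H\le L$ an adjacent edge group.
By 3, $\lcm(G)$ is a denominator of $L$.
Choose a subgroup $L_0\le L$ of finite index with $L_0=\pi_1X$ for a compact special cube complex $X$.
By 1, a local isometry $X\to S_\Gamma$ embeds $L_0$ in $A_\Gamma$.

The subgroup $H_0=H\cap L_0$ is quasiconvex in $L_0$.
By 2, it is represented by a local isometry $Y\to X$ with $Y$ compact, so it is convex in $A_\Gamma$.
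By Proposition~\ref{P:raag}, it is admissible in $A_\Gamma$.
Proposition~\ref{P:admissible} now shows in turn that $H_0$ is admissible in $L_0$, that $H_0$ is admissible in $L$, and that $H$ is admissible in $L$.
Theorem~\ref{T:main}, applied to the Bass--Serre tree with $d=\lcm(G)$, completes the proof.
\end{proof}

\end{document}
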